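\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\str}{\mathrm{str}}
\DeclareMathOperator{\Crit}{Crit}
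\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\SSupp}{SS}
\DeclareMathOperator{\Sym}{Sym}

\title{Stringy discriminants and a support theorem for families of minimal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to a projective family over a smooth base a birationally invariant cone of covectors, defined by Hodge theory. It computes the critical covectors of every smooth model with relatively semiample canonical bundle, much as stringy Hodge numbers compute the Hodge numbers of every crepant resolution. We deduce that the discriminant of such a model is a divisor, that the integral cohomology of its fibers is locally constant along the Whitney strata of this divisor, and that every support in the decomposition theorem is the closure of a stratum. For Calabi--Yau fibrations with smooth total space and trivial canonical bundle, we show that the singular support of the whole direct image equals that of the summand containing the volume form. In particular, such a fibration is smooth exactly where this summand has trivial local monodromy.
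\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A crepant resolution of a singular Calabi--Yau variety $Y$ is rarely unique, but by Kontsevich's theorem its Hodge numbers depend only on $Y$. Batyrev \cite{Bat} expressed them through the \emph{stringy Hodge--Deligne invariant} $\HD_{\str}(Y)$, which is defined for every log-terminal variety. Huang, Satriano, and Usatine \cite{HSU} recently constructed a cohomology theory that computes this invariant.

The varieties of mirror symmetry come in families $Y \to B$, and there one needs to know more. A crepant resolution $X \to Y$ computes the stringy Hodge numbers of the fibers wherever $X \to B$ is smooth. Where does smoothness fail, and where does the cohomology of the fibers change? Are these loci intrinsic to $Y$, and do they have a cohomological interpretation of their own?

For an arbitrary projective morphism $f: X \to B$ of smooth varieties, these loci can behave badly. The discriminant of $f$ is a divisor when $f$ is finite, by Zariski--Nagata purity, and when $f$ is a flat family of curves, by work of Dolgachev and Ramanujam \cite{Dol, Ram}. In higher relative dimension purity fails, because a dual variety need not be a hypersurface. Nor does the discriminant determine the supports of $Rf_*\Q_X$. Migliorini and Shende \cite{MS} bound these supports by \emph{higher discriminants}, which must be computed from the derivative of $f$ along its singular fibers. For integrable systems, the action of a group scheme gives much more precise results \cite{Ngo, MSY}.

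In this paper we show that these difficulties disappear when $K_X$ is relatively semiample. The discriminant is then a divisor, and its singularities control the derivative of $f$ at every point. There is no restriction on the dimension or the singularities of the fibers, and $f$ need not be flat.

\subsection{Main results}

Varieties are irreducible and defined over $\C$, and $B$ is a smooth variety of dimension $m$. A \emph{family} is a surjective projective morphism from a variety to $B$. All resolutions are projective.

\begin{notation}
Let $f: X \to B$ be a family with $X$ smooth. For $A \subset X$, set
\[
	\Crit(A/B) = \{ (b,\xi) \in T^*B \mid \xi \circ df_x = 0 \text{ for some } x \in A \cap f^{-1}(b) \}.
\]
The cone $\Crit(X/B)$ is closed. Its nonzero covectors lie exactly over the \emph{discriminant} $\Delta(X/B)$, the set of critical values of $f$.

For a proper closed subset $\Delta \subset B$, a \emph{Whitney stratification of $(B,\Delta)$} is a Whitney stratification of $B$ by smooth irreducible locally closed subvarieties, one of which is $B \smallsetminus \Delta$.
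\end{notation}

In Definition~\ref{def:stringy} we attach a closed cone $\Crit_{\str}(Y/B) \subset T^*B$ to every family $Y \to B$. It is built from the supports of the classes of roots of pluricanonical forms in the associated graded modules of Hodge modules. The \emph{stringy discriminant} $\Delta_{\str}(Y/B)$ is the closed set of points over which this cone has a nonzero covector.

\begin{maintheorem}\label{thm:A}
Let $Y \to B$ be a family.
\begin{enumerate}[(a)]
\item The cone $\Crit_{\str}(Y/B)$ depends only on the birational class of $Y$ over $B$.
\item Let $X \to B$ be a family birational to $Y$ over $B$, with $X$ smooth. If $X^\circ$ is the complement of the relative stable base locus of $K_X$, then
\[
	\Crit(X^\circ/B) \subset \Crit_{\str}(Y/B) \subset \Crit(X/B).
\]
\item Every irreducible component of $\Delta_{\str}(Y/B)$ has codimension one.
\item For every Whitney stratification of $(B, \Delta_{\str}(Y/B))$, the cone $\Crit_{\str}(Y/B)$ lies in the union of the conormal bundles of the strata.
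\end{enumerate}
\end{maintheorem}

The main consequence is the following support theorem.

\begin{maintheorem}\label{thm:B}
Let $f: X \to B$ be a family with $X$ smooth and $K_X$ semiample over $B$. Set $\Delta = \Delta(X/B)$, and fix any Whitney stratification of $(B,\Delta)$.
\begin{enumerate}[(a)]
\item Every irreducible component of $\Delta$ has codimension one. In particular, if $f$ is smooth outside a closed subset of $B$ of codimension at least two, then $f$ is smooth.
\item If $x \in X$ and $S$ is the stratum containing $f(x)$, then $df_x(T_xX) \supset T_{f(x)}S$.
\item Each sheaf $R^if_*\Z_X$ is locally constant on each stratum, and the support of each simple summand of $Rf_*\Q_X$ is the closure of a stratum.
\item Two such families that are birational over $B$ have the same cone $\Crit(X/B)$, and hence the same discriminant.
\end{enumerate}
\end{maintheorem}

For example, if $\Delta$ has normal crossings, then the integral cohomology of the singular fibers can change only where branches of $\Delta$ meet.

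When the canonical bundle itself is relatively generated, the critical covectors have a topological description. Let $d$ be the dimension of the general fiber. Over $B \smallsetminus \Delta$, let $\bV_f \subset R^df_*\Q$ be the smallest sub-variation of rational Hodge structure whose complexification contains all holomorphic $d$-forms on the fibers. We write $\SSupp$ for singular support.

\begin{maintheorem}\label{thm:C}
Let $f: X \to B$ be a family with $X$ smooth and $f^*f_*\omega_X \to \omega_X$ surjective, for example with $\omega_X$ trivial. Then
\[
	\SSupp(\IC(\bV_f)) = \SSupp(Rf_*\Q_X) = \Crit(X/B).
\]
In particular, $f$ is smooth over a point $b$ if and only if $\bV_f$ extends to a local system on an analytic neighborhood of $b$.
\end{maintheorem}

The last assertion is a criterion of N\'eron--Ogg--Shafarevich type. It implies that such a family is smooth whenever it is a $\Q$-homology fiber bundle, which answers for these families a question of Fern\'andez de Bobadilla and Koll\'ar \cite{FK}. We finally return to stringy Hodge numbers.

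\begin{maincorollary}\label{cor:D}
Let $Y \to B$ be a family such that $Y$ has canonical singularities, $K_Y$ is semiample over $B$, and $Y$ has a crepant resolution $X$. Then the fibers $Y_b$ with $b \notin \Delta_{\str}(Y/B)$ have canonical singularities, and they all have the same invariant $\HD_{\str}(Y_b)$.

This applies to every $b \in B$ in each of the following cases.
\begin{enumerate}[(a)]
\item Some family birational to $Y$ over $B$ is smooth outside a closed subset of $B$ of codimension at least two.
\item The sheaf $\omega_Y$ is trivial, and the variation $\bV_f$ of $f: X \to B$ extends to a local system on $B$.
\end{enumerate}
\end{maincorollary}

\begin{remark}
Two limitations should be noted. First, we do not prove Theorem~\ref{thm:B} when $K_X$ is only nef over $B$. That version would follow from the abundance conjecture, and it holds when $K_X$ is also big over $B$ by \cite[Theorem 3.24]{KM}. Second, Corollary~\ref{cor:D} requires a crepant resolution by a variety, so it does not have the generality of \cite{HSU}.
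\end{remark}

\begin{remark}
The use of roots of pluricanonical forms is due to Viehweg and Zuo \cite{VZ}. Its formulation through Hodge modules is due to Popa and Schnell \cite{PS14, PS17}, as is the upper bound in Lemma~\ref{lem:upper}. We add a matching lower bound, and a bound in terms of the discriminant alone (Proposition~\ref{prop:thom}), which rests on Saito's description of the Hodge filtration along a divisor.
\end{remark}

\section{Preliminaries}

\subsection{Hodge modules}

We use right $\cD$-modules. Set $\cS = \Sym T_B$, and regard graded $\cS$-modules as sheaves on $T^*B$.

\begin{notation}\label{not:W}
Let $W$ be a smooth scheme of pure dimension $n = m+d$, and let $g: W \to B$ be a projective morphism such that every component of $W$ dominates $B$. Let $\cK_g$ be the complex of graded $g^*\cS$-modules
\[
	\cO_W \otimes g^*\cS(-n) \to \dots \to \Omega^{n-1}_W \otimes g^*\cS(-1) \to \Omega^n_W \otimes g^*\cS,
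\]
placed in degrees $-n, \dots, 0$. In local coordinates $z_1, \dots, z_m$ on $B$, its differential is
\[
	\alpha \otimes P \mapsto \sum_i (g^*dz_i \wedge \alpha) \otimes \xi_i P,
\]
where $\xi_i \in \cS$ is the symbol of $\partial/\partial z_i$.
\end{notation}

We will use the following results of Saito \cite{Sai88, Sai90}. The formula in part (b) combines his strictness theorem with a formula of Laumon; see \cite[\S 2]{PS13} or \cite[\S 2]{PS17}.

\begin{theorem}\label{thm:saito}
\begin{enumerate}[(a)]
\item Restriction gives an equivalence from polarizable Hodge modules with strict support $B$ to generically defined polarizable variations of rational Hodge structure on $B$. Both categories are semisimple. We write $\cM(\bV)$ for the filtered $\cD$-module associated to $\bV$. Its perverse sheaf is $\IC(\bV)$.
\item For $g$ as in Notation~\ref{not:W}, the module $\cN = \mathcal{H}^0g_+\omega_W$ underlies a polarizable Hodge module. If its Hodge filtration is induced by $F_{-1}\omega_W = 0$ and $F_0\omega_W = \omega_W$, then
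\[
	\gr^F\cN \cong R^0g_*\cK_g
\]
as graded $\cS$-modules.
\item There is a filtered decomposition $\cN = \cM(R^dg_*\Q) \oplus \cN'$, where $\cN'$ is supported on a proper closed subset of $B$.
\end{enumerate}
\end{theorem}

We index Hodge filtrations as in (b). Thus $F_{-1}\cN = 0$ and $F_0\cN = g_*\omega_W$. This sheaf is torsion free, so $F_0\cN' = 0$, and
\begin{equation}\label{eq:lowest}
	F_0\cM(R^dg_*\Q) = g_*\omega_W.
\end{equation}

\begin{theorem}[{\cite[3.2.2, 3.2.3]{Sai88}}]\label{thm:V}
Let $t$ be the coordinate on $\bA^1$, and let $j$ be the inclusion of $\{t \neq 0\}$ in $B \times \bA^1$. Suppose that $(\cM, F)$ underlies a Hodge module on $B \times \bA^1$ whose strict support is not contained in $\{t = 0\}$. Then $\cM \subset j_*j^*\cM$, and
\[
	F_k\cM = \sum_{i \geq 0} \left( V_{<0}\cM \cap j_*j^*F_{k-i}\cM \right)\partial_t^i,
\]
where $V$ is the Kashiwara--Malgrange filtration along $t = 0$. The subsheaf $V_{<0}\cM$ is stable under $\cD_B$.
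\end{theorem}

\subsection{Stratifications and singular support}

\begin{notation}
For a nonzero regular function $h$ on $B$, let $\Lambda_h \subset T^*B$ be the closure of
\[
	\{ (b, \lambda\, dh_b) \mid h(b) \neq 0,\ \lambda \in \C \}.
\]
\end{notation}

The next theorem says that Whitney's conditions imply Thom's condition $a_h$.

\begin{theorem}[{\cite{BMM, Par}}]\label{thm:BMM}
Let $S \subset h^{-1}(0)$ be a stratum of a Whitney stratification of $(B, h^{-1}(0))$. If $b \in S$ and $(b,\xi) \in \Lambda_h$, then $\xi$ vanishes on $T_bS$.
\end{theorem}

We will also use three standard facts about singular support.

\begin{theorem}[{\cite[5.4.4, 8.4.1, 11.3.3]{KS}}]\label{thm:KS}
\begin{enumerate}[(a)]
\item If $f: X \to B$ is a family with $X$ smooth, then $\SSupp(Rf_*\Z_X)$ and $\SSupp(Rf_*\Q_X)$ lie in $\Crit(X/B)$.
\item If the singular support of a bounded complex lies in the union of the conormal bundles of a Whitney stratification, then its cohomology sheaves are locally constant on the strata.
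\item The singular support of $\IC(\bV)$ is the support of $\gr^F\cM(\bV)$.
\end{enumerate}
\end{theorem}

Part (b) is stated in \cite{KS} for $\mu$-stratifications. Complex Whitney stratifications are of this kind by \cite{Tei, Tro}.

\section{The cone of a volume form}

In this section we attach a cone to a single holomorphic form of top degree, and we bound it from both sides. Let $g: W \to B$ be as in Notation~\ref{not:W}, and set $\cM = \cM(R^dg_*\Q)$.

\begin{definition}
Let $\sigma \in H^0(W, \omega_W)$. By \eqref{eq:lowest}, $\sigma$ is a section of $\gr^F_0\cM$. We let $C(\sigma) \subset T^*B$ be the support of the submodule
\[
	\cS\sigma \subset \gr^F\cM \subset R^0g_*\cK_g.
\]
It is a closed cone, and its formation commutes with restriction to open subsets of $B$.
\end{definition}

\begin{lemma}\label{lem:birational}
If $\pi: W' \to W$ is projective and birational with $W'$ smooth, then $C(\pi^*\sigma) = C(\sigma)$.
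\end{lemma}

\begin{proof}
Over a dense open subset of $B$, pullback is a split injection of variations $R^dg_*\Q \to R^d(g\pi)_*\Q$. By Theorem~\ref{thm:saito}(a), it extends to a split injection of filtered modules $\cM \to \cM(R^d(g\pi)_*\Q)$. This map takes $\sigma$ to $\pi^*\sigma$ generically, and therefore everywhere, since $(g\pi)_*\omega_{W'}$ is torsion free. Thus $\sigma$ and $\pi^*\sigma$ have the same annihilator in $\cS$.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $w \in W$ and $\xi \in T^*_{g(w)}B$. If $\sigma(w) \neq 0$ and $\xi \circ dg_w = 0$, then $(g(w), \xi) \in C(\sigma)$.
\end{lemma}

\begin{proof}
Let $L$ be the fiber of $\omega_W$ at $w$. Regard it as a skyscraper sheaf in cohomological degree zero, on which $P \in \cS$ acts by the scalar $P(\xi)$. Consider the map
\[
	\Omega^n_W \otimes g^*\cS \to L, \qquad \alpha \otimes P \mapsto P(\xi)\,\alpha(w).
\]
It takes the differential of $\beta \otimes P$ to $P(\xi)\,(\xi \circ dg_w) \wedge \beta(w) = 0$. It therefore defines a morphism of complexes $\cK_g \to L$, and hence an $\cS$-linear map $R^0g_*\cK_g \to g_*L$. This map takes $\sigma$ to $\sigma(w) \neq 0$. So every $P$ that annihilates $\sigma$ satisfies $P(\xi) = 0$.
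\end{proof}

The following proposition is the key step.

\begin{proposition}\label{prop:thom}
Let $h$ be a nonzero regular function on $B$. If $C(\sigma)$ lies in the zero section over $\{h \neq 0\}$, then $C(\sigma) \subset \Lambda_h$.
\end{proposition}

\begin{proof}
We may assume that $B$ is affine and has \'etale coordinates $z_1, \dots, z_m$. Let $P(z,\xi) \in \cS$ be a homogeneous element that vanishes on $\Lambda_h$. Such elements cut out $\Lambda_h$, so it suffices to show that a power of $P$ annihilates $\sigma$.

Let $\widetilde{\cM} = \cM[\partial_t]$ be the direct image of $\cM$ under the graph embedding $(\mathrm{id}, h): B \to B \times \bA^1$. Its strict support is the graph of $h$, and
\[
	F_k\widetilde{\cM} = \bigoplus_{i \geq 0} (F_{k-i}\cM)\,\partial_t^i, \qquad \gr^F\widetilde{\cM} = (\gr^F\cM)[\tau],
\]
where $\tau$ is the symbol of $\partial_t$. The graph embedding takes $\partial/\partial z_i$ to $\partial/\partial z_i + (\partial h/\partial z_i)\partial_t$. Hence the symbol of the vector field $\partial/\partial z_i$ on $B \times \bA^1$ acts on $(\gr^F\cM)[\tau]$ as $\xi_i - \tau\,\partial h/\partial z_i$.

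Since $P(z, -\tau\, dh) = 0$, the polynomial $P(z, \xi - \tau\,dh)$ lies in the ideal $(\xi_1, \dots, \xi_m)$ of $\cS[\tau]$. By hypothesis, a power of this ideal annihilates $\sigma$ over $\{h \neq 0\}$. After replacing $P$ by a power, we may therefore assume that
\begin{equation}\label{eq:generic}
	P(z, \xi - \tau\,dh)\,\sigma = 0 \quad \text{over } \{h \neq 0\}.
\end{equation}

Let $k$ be the degree of $P$. Choose $Q \in \cD_B$ of order at most $k$ with symbol $P$, regard it as an operator on $B \times \bA^1$, and set $u = \sigma Q \in F_k\widetilde{\cM}$. Because $F_{-1}\widetilde{\cM} = 0$, Theorem~\ref{thm:V} gives $\sigma \in V_{<0}\widetilde{\cM}$. Thus $u \in V_{<0}\widetilde{\cM}$ as well. By \eqref{eq:generic}, the restriction of $u$ to $\{t \neq 0\}$ lies in $F_{k-1}$. A second application of Theorem~\ref{thm:V} gives
\[
	u \in V_{<0}\widetilde{\cM} \cap j_*j^*F_{k-1}\widetilde{\cM} \subset F_{k-1}\widetilde{\cM}.
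\]
Hence \eqref{eq:generic} holds over all of $B$. Its coefficient of $\tau^0$ is the equation $P(z,\xi)\,\sigma = 0$.
\end{proof}

\section{The stringy discriminant}

In this section we define $\Crit_{\str}$ and prove Theorem~\ref{thm:A}.

\begin{notation}\label{not:root}
Let $f: X \to B$ be a family with $X$ smooth, let $N \geq 1$, and let $s$ be a nonzero section of $\omega_X^{\otimes N}$. The equation $\rho^N = s$ defines a hypersurface in the total space of $\omega_X$. It is finite and flat over $X$, and \'etale over $\{s \neq 0\}$. In particular it is reduced, and each of its components dominates $X$.

Let $W$ be a resolution of this hypersurface that is an isomorphism over $\{s \neq 0\}$. Let $p: W \to X$ be the projection, and set $g = f \circ p$. The tautological section $\rho \in H^0(W, p^*\omega_X)$ has an image $\sigma_s \in H^0(W, \omega_W)$, and we set
\[
	C(s) = C(\sigma_s).
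\]
By Lemma~\ref{lem:birational}, this cone does not depend on $W$.
\end{notation}

\begin{lemma}\label{lem:upper}
We have $\Crit(\{s \neq 0\}/B) \subset C(s) \subset \Crit(X/B)$.
\end{lemma}

\begin{proof}
If $s(x) \neq 0$, then $p$ is \'etale at each point $w$ over $x$, and $\sigma_s(w) \neq 0$. The first inclusion thus follows from Lemma~\ref{lem:lower}.

For the second we follow \cite{PS14, PS17}. Multiplication by $\rho$, followed by pullback of forms, is a morphism of complexes $p^*(\omega_X^{-1} \otimes \cK_f) \to \cK_g$. The terms of $\cK_f$ are locally free, so adjunction gives an $\cS$-linear map
\[
	R^0f_*(\omega_X^{-1} \otimes \cK_f) \to R^0g_*\cK_g.
\]
The last term of $\omega_X^{-1} \otimes \cK_f$ is $f^*\cS$, and the map takes the class of its section $1$ to $\sigma_s$.

On $X \times_B T^*B$, the complex $\cK_f$ is the Koszul complex of the section $(x,\xi) \mapsto \xi \circ df_x$ of the pullback of $\Omega^1_X$. It is exact wherever this section is nonzero. Therefore $R^0f_*(\omega_X^{-1} \otimes \cK_f)$ is supported on $\Crit(X/B)$, and so is $\cS\sigma_s$.
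\end{proof}

\begin{definition}\label{def:stringy}
Let $Y \to B$ be a family, let $X \to Y$ be a resolution, and let $f: X \to B$ be the induced map. We define $\Crit_{\str}(Y/B)$ to be the closure in $T^*B$ of the union of the cones $C(s) \subset T^*U$. Here $U$ ranges over the nonempty open subsets of $B$, and $s$ ranges over the nonzero pluricanonical forms on $f^{-1}(U)$.
\end{definition}

This construction commutes with restriction to open subsets of $B$. The cone is empty if there are no such forms.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
(a) Let $X_1$ and $X_2$ be families with smooth total space that are birational over $B$. They have the same pluricanonical forms over each open set $U$. For such a form $s$, the two pairs $(W, \sigma_s)$ are birational over $U$. Applying Lemma~\ref{lem:birational} to a common resolution shows that they define the same cone. In particular, Definition~\ref{def:stringy} does not depend on $X$.

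(b) Every point of $X^\circ$ lies in the nonvanishing locus of a pluricanonical form defined over an open subset of $B$. The claim now follows from Lemma~\ref{lem:upper}, since $\Crit(X/B)$ is closed.

For the remaining parts, write $\Delta = \Delta_{\str}(Y/B)$. This is a proper subset of $B$, by (b) and generic smoothness. Let $h$ be a nonzero regular function that vanishes on $\Delta$. Each $C(s)$ lies in the zero section over $\{h \neq 0\}$, so Proposition~\ref{prop:thom} gives
\begin{equation}\label{eq:bound}
	\Crit_{\str}(Y/B) \subset \Lambda_h.
\end{equation}
The same holds after replacing $B$ by any open subset.

(c) Suppose that $\Delta$ has a component of codimension at least two. After shrinking $B$ around a general point of this component, we may assume that $\Delta$ is nonempty and lies in $\{h_1 = h_2 = 0\}$, where $dh_1$ and $dh_2$ are everywhere linearly independent. Then $\Lambda_{h_i}$ is the line bundle spanned by $dh_i$, so $\Lambda_{h_1} \cap \Lambda_{h_2}$ is the zero section. By \eqref{eq:bound}, $\Delta$ is empty, which is a contradiction.

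(d) There is nothing to prove over $B \smallsetminus \Delta$. Near a point of $\Delta$, part (c) lets us write $\Delta = h^{-1}(0)$. The claim then follows from \eqref{eq:bound} and Theorem~\ref{thm:BMM}.
\end{proof}

\section{Supports of direct images}

We now apply the preceding results to smooth models.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The relative stable base locus of $K_X$ is empty. Thus Theorem~\ref{thm:A}(b) gives
\[
	\Crit(X/B) = \Crit_{\str}(X/B), \qquad \Delta = \Delta_{\str}(X/B).
\]
Parts (a) and (d) follow from parts (c) and (a) of Theorem~\ref{thm:A}, respectively. By Theorem~\ref{thm:A}(d),
\begin{equation}\label{eq:strata}
	\Crit(X/B) \subset \bigcup_S T^*_SB.
\end{equation}
In other words, every covector that vanishes on $df_x(T_xX)$ vanishes on $T_{f(x)}S$. This proves (b).

The first assertion of (c) follows from \eqref{eq:strata} and Theorem~\ref{thm:KS}(a,b). For the second, let $Z$ be the support of a simple summand of $Rf_*\Q_X$. The conormal variety of $Z$ lies in the singular support of that summand, and hence in $\bigcup_S T^*_SB$. This conormal variety and all of the bundles $T^*_SB$ are irreducible of dimension $m$. So it is the closure of some $T^*_SB$, and $Z = \overline{S}$.
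\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Over $B \smallsetminus \Delta$, choose a decomposition of variations $R^df_*\Q = \bV_f \oplus \bV'$. By \eqref{eq:lowest},
\[
	f_*\omega_X = F_0\cM(\bV_f) \oplus F_0\cM(\bV').
\]
Since $\bV'$ has no classes of type $(d,0)$, the second summand is generically zero. It is also torsion free, so it is zero. Thus every local section $\sigma$ of $f_*\omega_X$ lies in $\gr^F\cM(\bV_f)$, and Theorem~\ref{thm:KS}(c) gives $C(\sigma) \subset \SSupp(\IC(\bV_f))$.

By hypothesis, for each $x \in X$ there is such a section with $\sigma(x) \neq 0$. Lemma~\ref{lem:lower} therefore gives the first inclusion in
\[
	\Crit(X/B) \subset \SSupp(\IC(\bV_f)) \subset \SSupp(Rf_*\Q_X) \subset \Crit(X/B).
\]
The second holds because a shift of $\IC(\bV_f)$ is a summand of $Rf_*\Q_X$. The third is Theorem~\ref{thm:KS}(a).

If $\bV_f$ extends to a local system near $b$, then $\IC(\bV_f)$ is a shift of that local system near $b$. Its singular support has no nonzero covector over $b$, so $f$ is smooth over $b$. The converse is immediate.
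\end{proof}

\section{Stringy Hodge numbers of the fibers}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Let $\pi: X \to Y$ be the crepant resolution. Then $K_X = \pi^*K_Y$ is semiample over $B$, so $\Delta(X/B) = \Delta_{\str}(Y/B)$ by Theorem~\ref{thm:A}(b).

In case (a), resolve the given family without changing it over the locus where it is smooth. By Theorem~\ref{thm:A}(b), the stringy discriminant has codimension at least two, and so it is empty by Theorem~\ref{thm:A}(c). In case (b), it is empty by Theorem~\ref{thm:C}. It therefore remains to prove the first assertion, and we may assume that $X \to B$ is smooth.

The fibers of $Y \to B$ are images of the fibers of $X \to B$, so they have pure dimension $d$. Since $Y$ has rational singularities, it is Cohen--Macaulay, and hence flat over $B$. Derived base change applied to $R\pi_*\cO_X = \cO_Y$ now gives
\[
	R\pi_{b*}\cO_{X_b} = \cO_{Y_b}.
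\]
Thus $Y_b$ is normal and $\pi_b$ has connected fibers. As both fibers have pure dimension $d$, the map $\pi_b$ is birational on each component.

Choose $N$ so that $NK_Y$ is Cartier, and let $L$ be the restriction of $\cO_Y(NK_Y)$ to $Y_b$. By adjunction, $\pi_b^*L \cong \omega_{X_b}^{\otimes N}$. Since $\pi_b$ is an isomorphism over the complement of a subset of codimension two in $Y_b$, we get $L \cong \cO_{Y_b}(NK_{Y_b})$. The exceptional divisor $K_{X_b} - \pi_b^*K_{Y_b}$ is then $\Q$-linearly trivial, and hence zero.

So $\pi_b$ is a crepant resolution. It follows that $Y_b$ has canonical singularities and, by \cite{Bat}, that $\HD_{\str}(Y_b)$ is the Hodge--Deligne polynomial of $X_b$. This polynomial is constant in a smooth projective family.
\end{proof}

\section{Examples: the role of the hypotheses}

\begin{example}
Theorem~\ref{thm:B} needs a hypothesis on $K_X$, even for flat families. Let $B = \bP^5$ be the space of nonzero $2 \times 3$ matrices up to scale, and consider the classical example
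\[
	X = \{ (x,y,A) \in \bP^1 \times \bP^2 \times B \mid x^{T}Ay = 0 \}.
\]
This variety is a projective bundle over $\bP^1 \times \bP^2$, so it is smooth. Its fiber over $A$ is singular exactly when $A$ has rank one. The discriminant therefore has codimension two.
\end{example}

\begin{example}
Semiampleness is not enough for Theorem~\ref{thm:C}. Let $E$ be an elliptic curve. Let $\mu_2$ act on $E \times \bA^1$ by a translation of order two on $E$ and by a sign on $\bA^1$. The quotient $X$ is smooth and $2K_X \sim 0$. The map $f: X \to \bA^1/\mu_2$ has a double fiber, although every $R^if_*\Q_X$ is constant.
\end{example}

\begin{example}
For a singular minimal family, the ordinary discriminant need not be pure, although the stringy discriminant always is. Let $G \subset \bigwedge^2\C^5$ be the affine cone over the Grassmannian $\mathrm{Gr}(2,5)$. It has Gorenstein canonical singularities.

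The dual variety of $\mathrm{Gr}(2,5)$ has codimension three, so a general pencil of linear forms $\langle \ell_1, \ell_2 \rangle$ misses it. Hence $(\ell_1,\ell_2): G \to \bA^2$ is a submersion away from the vertex. Compactify it to
\[
	Y_0 = \{ ([x : x_0], b) \in \bP^{10} \times \bA^2 \mid x \in G,\ \ell_i(x) = b_ix_0 \text{ for } i = 1,2 \}.
\]
Each fiber meets $\{x_0 = 0\}$ in the same smooth linear section of the Grassmannian. Thus $Y_0 \to \bA^2$ is smooth away from the vertex. Its relative canonical bundle is $\cO(-4)$.

Let $Y$ be the double cover of $Y_0$ branched along a general hypersurface of degree ten, restricted to a small Zariski neighborhood $B$ of the origin. Then $Y$ has canonical singularities, $K_Y$ is ample over $B$, and only the fiber over the origin is singular. By Theorem~\ref{thm:A}, the stringy discriminant of $Y \to B$ is empty.
\end{example}

\begin{thebibliography}{BMM94}

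\bibitem[Bat98]{Bat}
V.~Batyrev, \emph{Stringy Hodge numbers of varieties with Gorenstein canonical singularities}, in Integrable systems and algebraic geometry (Kobe/Kyoto, 1997), World Scientific, 1998.

\bibitem[BMM94]{BMM}
J.~Brian\c{c}on, P.~Maisonobe, and M.~Merle, \emph{Localisation de syst\`emes diff\'erentiels, stratifications de Whitney et condition de Thom}, Invent. Math. 117 (1994).

\bibitem[Dol69]{Dol}
I.~Dolgachev, \emph{On the purity of the degeneration loci of families of curves}, Invent. Math. 8 (1969).

\bibitem[FK12]{FK}
J.~Fern\'andez de Bobadilla and J.~Koll\'ar, \emph{Homotopically trivial deformations}, J. Singul. 5 (2012).

\bibitem[HSU26]{HSU}
J.~Huang, M.~Satriano, and J.~Usatine, \emph{A cohomological interpretation for stringy Hodge numbers}, arXiv:2602.19344.

\bibitem[KM98]{KM}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

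\bibitem[KS90]{KS}
M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[MS18]{MS}
L.~Migliorini and V.~Shende, \emph{Higher discriminants and the topology of algebraic maps}, Algebr. Geom. 5 (2018); arXiv:1307.4059.

\bibitem[MSY23]{MSY}
D.~Maulik, J.~Shen, and Q.~Yin, \emph{Fourier--Mukai transforms and the decomposition theorem for integrable systems}, arXiv:2301.05825.

\bibitem[Ng\^o10]{Ngo}
B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).

\bibitem[Par93]{Par}
A.~Parusi\'nski, \emph{Limits of tangent spaces to fibres and the $w_f$ condition}, Duke Math. J. 72 (1993).

\bibitem[PS13]{PS13}
M.~Popa and C.~Schnell, \emph{Generic vanishing theory via mixed Hodge modules}, Forum Math. Sigma 1 (2013).

\bibitem[PS14]{PS14}
M.~Popa and C.~Schnell, \emph{Kodaira dimension and zeros of holomorphic one-forms}, Ann. of Math. 179 (2014).

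\bibitem[PS17]{PS17}
M.~Popa and C.~Schnell, \emph{Viehweg's hyperbolicity conjecture for families with maximal variation}, Invent. Math. 208 (2017).

\bibitem[Ram70]{Ram}
C.~P.~Ramanujam, \emph{On a certain purity theorem}, J. Indian Math. Soc. 34 (1970).

\bibitem[Sai88]{Sai88}
M.~Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).

\bibitem[Sai90]{Sai90}
M.~Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).

\bibitem[Tei82]{Tei}
B.~Teissier, \emph{Vari\'et\'es polaires II}, in Algebraic geometry (La R\'abida, 1981), Lecture Notes in Math. 961, Springer, 1982.

\bibitem[Tro89]{Tro}
D.~Trotman, \emph{Une version microlocale de la condition $(w)$ de Verdier}, Ann. Inst. Fourier 39 (1989).

\bibitem[VZ02]{VZ}
E.~Viehweg and K.~Zuo, \emph{Base spaces of non-isotrivial families of smooth minimal models}, in Complex geometry (G\"ottingen, 2000), Springer, 2002.

\end{thebibliography}

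\end{document}
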